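\documentclass[reqno,12pt]{amsart}
\usepackage{geometry,amssymb,booktabs,enumerate}
\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\J}{\mathcal J}
\newcommand{\w}{\mathbf w}
\newcommand{\Ent}{\mathrm H}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Lower bounds for $L^1$ norms of eigenfunctions]{Non-concentration and $L^1$ lower bounds for eigenfunctions in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that on every closed negatively curved manifold the Sogge--Zelditch lower bound for the $L^1$ norm of Laplace eigenfunctions improves by a power of the frequency. On hyperbolic surfaces we reduce the exponent from $1/4$ to $1/20+\epsilon$.
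\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $n\ge2$ with Laplacian $\Delta\ge0$, and let
\[
\Delta\varphi=\lambda^2\varphi,\qquad \|\varphi\|_{2}=1,\qquad \lambda\ge1 .
\]
The $L^1$ norm of $\varphi$ measures how small a set can carry its mass. Sogge and Zelditch deduced the following bound from Sogge's $L^q$ estimates \cite{Sog88}.

\begin{theorem}[\cite{SZ11}]\label{thm:SZ}
On every closed manifold, $\|\varphi\|_{1}\gg\lambda^{-(n-1)/4}$.
\end{theorem}

This is sharp on the sphere, where the highest weight harmonics live on a tube of volume about $\lambda^{-(n-1)/2}$. In negative curvature much more is expected. Berry's random wave model \cite{Ber77} predicts $\|\varphi\|_1\asymp1$, and Sarnak's sup-norm conjecture for hyperbolic surfaces \cite{Sar95} implies $\|\varphi\|_1\gg_\epsilon\lambda^{-\epsilon}$.

Blair--Sogge \cite{BS18} improved Theorem~\ref{thm:SZ} by a power of $\log\lambda$ in nonpositive curvature. Huang--Sogge \cite{HS25} gained every power of $\log\lambda$ in negative curvature. For Hecke--Maass forms on compact arithmetic surfaces, a gain of a power of $\lambda$ follows from Marshall's work \cite{Mar16}. All these results rest on upper bounds for $\|\varphi\|_q$ with $q>2$, where only logarithmic gains are known without Hecke operators. As far as we know, it has been open whether negative curvature alone improves the exponent in Theorem~\ref{thm:SZ}, even for hyperbolic surfaces.

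A second line of work concerns weak limits of eigenfunctions. These have positive entropy \cite{Ana08,AN07}, and on hyperbolic surfaces they have full support \cite{DJ18}. See also the recent work of Cohen--Li--Tao \cite{CLT26} on surfaces with cusps. Such statements do not bound $\|\varphi\|_1$, because sets of tiny volume can be equidistributed.

We prove that the exponent does improve, in every dimension. Table~\ref{tab} compares the bounds.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume that the geodesic flow of $M$ is Anosov, as is the case when $M$ has negative sectional curvature. There are $\vartheta<(n-1)/2$ and $c>0$ such that, for all large $\lambda$ and all measurable $\Omega\subset M$,
\begin{equation}\label{eq:main}
\vol(\Omega)\le\lambda^{-\vartheta}\quad\Longrightarrow\quad\int_{M\setminus\Omega}|\varphi|^2\ge c .
\end{equation}
Consequently $\|\varphi\|_p\gg\lambda^{-\vartheta(1/p-1/2)}$ for $1\le p<2$. If $M$ is a hyperbolic surface, then every $\vartheta>1/10$ is admissible, so that
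\[
\|\varphi\|_{1}\gg_\epsilon\lambda^{-1/20-\epsilon}.
\]
\end{theorem}

\begin{table}[htbp]
\centering
\caption{Lower bounds for $\lambda^{(n-1)/4}\|\varphi\|_1$}\label{tab}
\begin{tabular}{l|l|l}
\toprule
Source & Hypothesis & Bound\\
\midrule
Sogge--Zelditch \cite{SZ11} & none & $1$\\
Blair--Sogge \cite{BS18} & nonpositive curvature & $(\log\lambda)^{c}$\\
Huang--Sogge \cite{HS25} & negative curvature & $(\log\lambda)^{A}$ for all $A$\\
Theorem~\ref{thm:main} & Anosov flow & $\lambda^{c}$\\
Theorem~\ref{thm:main} & hyperbolic surface & $\lambda^{1/5-\epsilon}$\\
\bottomrule
\end{tabular}
\end{table}

We do not reach the conjectured bound $\lambda^{-\epsilon}$, and we have no reason to think that $1/20$ is optimal. The loss arises in Lemma~\ref{lem:cover}. The nonlinear uncertainty principle of Cohen--Dyatlov \cite{CD26} may allow a further gain, which we do not pursue.

Section~\ref{sec:prelim} collects tools from semiclassical analysis and representation theory, and Section~\ref{sec:proof} contains the proof. We do not try to bound $\|\varphi\|_q$. Instead we discard the part of $\varphi$ carried by heavy geodesic tubes, and show that a fixed fraction of the mass remains.

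The scheme for this resembles one in Soares's work on resonances of infinite-area surfaces \cite{Soa26}. He concatenates refined transfer operators whose resolutions can be chosen independently, and he estimates a product of three of them in which each factor has its own task. On a hyperbolic surface we likewise cut a trajectory of length about $\log\lambda$ into three blocks. The middle block confines $\varphi$ to a small box in phase space. In that box the two outer blocks become the frequency and the position of a finite Fourier transform, so each carries at least half of the maximal entropy. We then concatenate blocks of independently chosen lengths to show that this much entropy cannot fit into heavy tubes. In variable curvature, blocks of one length suffice. The Fourier decay theorem used in \cite{Soa26} is not needed here.

Several ideas are borrowed. The use of an entropic uncertainty principle at the Ehrenfest time, with its threshold $1/2$, is due to Anantharaman--Nonnenmacher \cite{AN07}, and Section~\ref{sec:anosov} follows the word counting of \cite{Ana08}. Ledrappier--Lindenstrauss \cite{LL03} found that the same threshold governs projections of invariant measures to the surface. Our $L^4$ estimate follows Fefferman \cite{Fef73} and C\'ordoba \cite{Cor77}, and the covering argument is in the spirit of Ornstein--Weiss \cite{OW83}.

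\subsection{Notation}
We use $\ll$, $\gg$, $\asymp$ and $O(\cdot)$ in the usual way, with constants that may depend on $M$ and on parameters already fixed. The symbol $o(1)$ refers to $\lambda\to\infty$. A quantity is \emph{negligible} if it is $O_A(\lambda^{-A})$ for all $A$. Distances between probability vectors are taken in $\ell^1$, and $\Ent$ is Shannon entropy with natural logarithms.

\subsection{Use of AI}
This paper was written by an AI language model and has not been checked by a human reader.

\section{Preliminaries}\label{sec:prelim}

\subsection{Semiclassical calculus}\label{sec:calc}
In Sections~\ref{sec:calc}--\ref{sec:KN} and~\ref{sec:anosov} we rescale the metric so that balls of radius $10$ are strongly convex. Put $h=1/\lambda$. Let $\Phi^s$ be the Hamiltonian flow of $|\xi|^2/2$, which is the geodesic flow on $S^*M$. Fix a smooth cutoff $0\le\chi_0\le1$ supported near $1$ and equal to $1$ on a smaller neighborhood of $1$. Set $\Pi=\chi_0(h\sqrt\Delta)$.

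Let $\mathcal S$ be the class of symbols supported in a fixed compact subset of $T^*M\setminus0$ with $\partial^\alpha a=O(h^{-|\alpha|/10})$. A function on $S^*M$ with such bounds is regarded as a symbol by extending it homogeneously of degree $0$ and multiplying by $\chi_0(|\xi|)$. For $\mathcal S$, the product and adjoint formulas, the bound $\|\Op(a)\|\le\sup|a|$, the sharp G\aa rding inequality, and Egorov's theorem for $e^{is\sqrt\Delta}$ with $|s|\le1$ hold up to errors $O(h^{1/2})$; see \cite{Zwo12}.

Write $\mu(a)=\operatorname{Re}\langle\Op(a)\varphi,\varphi\rangle$. Since $(h^2\Delta-1)\varphi=0$, only the values of $a$ on $S^*M$ matter up to these errors. Thus, for real $a,b\in\mathcal S$,
\begin{equation}\label{eq:mu}
\|\Op(a)\varphi\|_2^2=\mu(a^2)+O(h^{1/2}),\qquad
a\le b\text{ on }S^*M\ \Rightarrow\ \mu(a)\le\mu(b)+O(h^{1/2}).
\end{equation}

\subsection{Words and the dispersive estimate}\label{sec:words}
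Let $U=e^{-ih\Delta/2}$ and $B(j)=U^{-j}BU^j$. Given a smooth nonnegative partition of unity $P_1,\dots,P_D$ on $M$ and a word $\w=w_0\cdots w_{m-1}$, put
\[
A_\w=P_{w_{m-1}}(m-1)\cdots P_{w_0}(0),\qquad a_\w=\prod_{j<m}P_{w_j}\circ\Phi^j .
\]
We use the following form of Anantharaman's main estimate.

\begin{prop}[{\cite[Theorem~1.3.3]{Ana08}}]\label{prop:disp}
If the geodesic flow is Anosov, there are $\epsilon_0,\Lambda>0$, depending only on $M$, with the following property. If the supports of the $P_i$ have diameter at most $\epsilon_0$ and $K>0$ is fixed, then for small $h$ and all words of length $m\le K\log\lambda$,
\[
\|A_\w\varphi\|_2\le h^{-n}e^{-\Lambda m}.
\]
\end{prop}

We also need two standard facts; see \cite{BR02,Ana08,AN07}. First, there is $\delta_1>0$, depending only on $M$ and $D$, such that Egorov's theorem holds in $\mathcal S$ up to time $\delta_1\log\lambda$. Moreover, for every set $\mathcal G$ of words of length $m\le\delta_1\log\lambda$,
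\begin{equation}\label{eq:egorov}
\sum_{\w\in\mathcal G}A_\w\Pi=\Op\big(a_{\mathcal G}\chi_0(|\xi|)\big)+o(1),\qquad a_{\mathcal G}=\sum_{\w\in\mathcal G}a_\w\in[0,1],
\end{equation}
where the symbol lies in $\mathcal S$. Second, when a word of length $O(\log\lambda)$ is applied to $\varphi$, inserting $\Pi$ between its letters causes a negligible error.

\subsection{Kakeya--Nikodym bounds}\label{sec:KN}
Let $\|u\|_{\mathrm{KN}}$ be the supremum of the $L^2$ norms of $u$ over the $\lambda^{-1/2}$-neighborhoods of geodesic segments of length one.

\begin{prop}[{\cite[Theorem~1.1]{BS17}}]\label{prop:KN}
Let $\frac{2(n+2)}n<q<\frac{2(n+1)}{n-1}$. There is $\theta=\theta(n,q)>0$ with the following property. If $\|u\|_2+\lambda^{-1}\|(\Delta-\lambda^2)u\|_2\le1$ and the $\sqrt\Delta$-spectrum of $u$ lies in $[0,2\lambda]$, then
\[
\|u\|_q\ll\lambda^{\frac{n-1}2(\frac12-\frac1q)}\|u\|_{\mathrm{KN}}^{\theta}.
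\]
\end{prop}

\subsection{The principal series}
In the rest of this section $M=\Gamma\backslash\mathbb H^2$ is a hyperbolic surface. After passing to a double cover we may assume that $\Gamma\subset G=\mathrm{PSL}_2(\R)$. Functions on $M$ are the right $\mathrm{SO}(2)$-invariant functions on $\X=\Gamma\backslash G$, and we normalize Haar measure $dp$ so that the $L^2$ norms agree. Put
\[
a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
u_x=\begin{pmatrix}1&0\\x&1\end{pmatrix},\qquad
v_y=\begin{pmatrix}1&y\\0&1\end{pmatrix}.
\]
Then $a_{-s}u_xa_s=u_{e^sx}$ and $a_{-s}v_ya_s=v_{e^{-s}y}$.

For real $\tau$, the principal series acts unitarily on $L^2(\R)$ by
\[
R_\tau\begin{pmatrix}a&b\\c&d\end{pmatrix}f(x)=|bx+d|^{-1-2i\tau}f\Big(\frac{ax+c}{bx+d}\Big).
\]
Its spherical vector is $e_\tau(x)=\pi^{-1/2}(1+x^2)^{-1/2-i\tau}$. We identify $G/\mathrm{SO}(2)$ with the upper half-plane by $u_\xi a_s\mapsto-\xi+ie^{-s}$. If $g\mapsto z$, then
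\[
R_\tau(g)e_\tau=E^\tau_z,\qquad E_z^\tau(x)=\pi^{-1/2}\Big(\frac{\operatorname{Im}z}{|x-z|^2}\Big)^{1/2+i\tau}.
\]

Write $\lambda^2=\frac14+t^2$. There is an isometry $J\colon L^2(\R)\to L^2(\X)$ with $Je_t=\varphi$ and $J(R_t(g)f)(p)=Jf(pg)$. Define $T$ by $e^{2T}=t/\pi$, and set
\[
f^{(s)}(x)=e^{s/2}f(e^sx),\qquad \J f=Jf^{(T)} .
\]
The formula for $R_t$ gives
\begin{equation}\label{eq:trans}
\J\big(f(\cdot+\xi)\big)(p)=\J f(pu_{\xi e^{-T}}),\qquad |\J f^{(s)}(p)|=|\J f(pa_s)| .
\end{equation}
For each fixed $f\in L^2(\R)$ we also have, uniformly in $|y|\le t^{1/3}$,
\begin{equation}\label{eq:mod}
\big\|\J(e^{-2\pi ixy}f)-\J f(\,\cdot\,v_{ye^{-T}})\big\|_2=o(1).
\end{equation}
Indeed, by density we may take $f\in C_c^\infty$. After rescaling, $v_{ye^{-T}}$ sends $f$ to
\[
|1+\pi xy/t|^{-1-2it}f\big(x/(1+\pi xy/t)\big),
\]
and \eqref{eq:mod} follows from $y^2/t=o(1)$.

\subsection{A lift of the eigenfunction}
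Fix a nonzero $\omega\in C_c^\infty(-1,1)$ with $\omega\ge0$, and put
\begin{align*}
F_\tau(x)&=\int\omega(s)e^{-its}R_\tau(a_s)e_\tau(x)\,ds\\
&=\pi^{-1/2}\int\omega(s)e^{s/2+i(\tau-t)s}(1+e^{2s}x^2)^{-1/2-i\tau}\,ds .
\end{align*}
Set $c_t=\|F_t\|_2^{-1}$ and $\Psi=c_tJF_t$. Then $|\Psi|^2dp$ is a probability measure on $\X$, a variant of the microlocal lift used in \cite{Lin01}.

Fix a real even function $\varkappa$ with $\varkappa(0)=1$ and $\hat\varkappa\in C_c^\infty(-1,1)$. Let
\[
\varkappa_t(\tau)=\frac{\varkappa(\tau-t)+\varkappa(\tau+t)}{1+\varkappa(2t)},\qquad
\mathcal K=\varkappa_t\big(\sqrt{\Delta-1/4}\big).
\]
Then $\mathcal K\varphi=\varphi$. The kernel of $\mathcal K$ on $\mathbb H^2$ vanishes at distances greater than $1$, and by spherical inversion \cite{Hel84} it equals
\begin{equation}\label{eq:kernel}
K(z,z')=\frac1{2\pi}\int_0^\infty\varkappa_t(\tau)\langle E_z^\tau,E_{z'}^\tau\rangle\,\tau\tanh(\pi\tau)\,d\tau .
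\end{equation}
Define $\mathcal B\colon L^2(M)\to L^2(\X)$ by
\[
\mathcal Bu(p)=c_t\int\omega(s)e^{-its}\,\mathcal Ku(pa_s)\,ds .
\]
In particular $\mathcal B\varphi=\Psi$.

\begin{lemma}\label{lem:lift}
\begin{enumerate}[(i)]
\item For $t/2\le\tau\le2t$ and every $A$,
\[
|F_\tau(x)|\ll_A(1+|x|)^{-1}\Big(1+\frac{t\min(x^2,1)}{1+|\tau-t|}\Big)^{-A}.
\]
\item We have $c_t\asymp t^{1/4}$, and $\Psi=\J f_t$ for unit vectors $f_t$ that converge in $L^2(\R)$ as $t\to\infty$.
\item We have $\|\mathcal B\|\ll1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first $s$-derivative of $\log(1+e^{2s}x^2)$ is $\asymp\min(x^2,1)$, and the higher ones are $O(\min(x^2,1))$. Integration by parts gives (i).

The function $F_t(e^{-T}x)$ converges pointwise to $\pi^{-1/2}\int\omega(s)e^{s/2-i\pi e^{2s}x^2}ds$, which is nonzero at $x=0$. By (i) it also converges in $L^2$. This proves (ii).

Orthogonal eigenfunctions generate orthogonal subrepresentations of $L^2(\X)$, so $\mathcal B$ maps an orthonormal eigenbasis to an orthogonal family. A basis element with parameter $\tau\in[t/2,2t]$ has an image of norm $c_t|\varkappa_t(\tau)|\,\|F_\tau\|_2$. This is bounded, since (i) gives $\|F_\tau\|_2\ll t^{-1/4}(1+|\tau-t|)^{1/4}$. For all other parameters, including the imaginary ones, $\varkappa_t(\tau)$ is negligible.
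\end{proof}

\subsection{Refined partitions}\label{sec:letters}
Fix an integer $k\ge2$, and put
\[
N=\big\lfloor e^{(T-\sqrt T)/k}\big\rfloor,\qquad \ell=\log N,\qquad b=T-k\ell .
\]
Thus $b\to\infty$, $b=o(\ell)$ and $N\le t^{1/(2k)}$. Let $d$ be the distance on $\X$ induced by a left-invariant Riemannian metric, and let $d_\ell(p,p')=\max_{0\le s\le\ell}d(pa_s,p'a_s)$. Fix $r_0>0$ small compared with the injectivity radius of $\X$.

\begin{lemma}\label{lem:letters}
There is a nonnegative partition of unity $(\chi_\alpha)_{\alpha\in\A}$ on $\X$ such that:
\begin{enumerate}[(i)]
\item $|\A|\ll N$;
\item each support has $d_\ell$-diameter at most $4r_0$, and each $d_\ell$-ball of radius $r_0$ meets $O(1)$ supports;
\item $\sum_\alpha|\chi_\alpha(p)-\chi_\alpha(p')|\ll d_\ell(p,p')$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $r\le10r_0$, the $d_\ell$-ball of radius $r$ about $p$ is comparable to
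\[
\{pu_xv_ya_s:|x|\le re^{-\ell},\ |y|\le r,\ |s|\le r\},
\]
so it has measure $\asymp r^3/N$. Take a maximal $r_0$-separated set $\{p_\alpha\}$ for $d_\ell$, and divide the functions $\max(0,2r_0-d_\ell(\cdot,p_\alpha))$ by their sum. The sum is at least $r_0$, and comparison of volumes gives (i)--(iii).
\end{proof}

For $\w=w_1\cdots w_{2k}\in\A^{2k}$ define
\[
\chi_\w(p)=\prod_{j=1}^{2k}\chi_{w_j}(pa_{(j-k-1)\ell}),\qquad P(\w)=\int_\X\chi_\w|\Psi|^2\,dp .
\]
Then $P$ is a probability vector, and $\w$ describes the trajectory during the time interval $[-k\ell,k\ell]$.

\subsection{Entropy}
If two laws on a finite set $S$ are at distance $o(1)$, their entropies differ by $o(\log|S|)+O(1)$. We will also use the entropic uncertainty principle \cite{MU88}. It states that if $\mathbf x$ is a unit vector in $\mathbb C^N$ and $\hat{\mathbf x}$ is its unitary discrete Fourier transform, then
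\begin{equation}\label{eq:MU}
\Ent(|\mathbf x|^2)+\Ent(|\hat{\mathbf x}|^2)\ge\log N .
\end{equation}

\section{Proof of the main theorem}\label{sec:proof}

The theorem follows by duality from the existence of a good test function.

\begin{prop}\label{prop:test}
Assume that the geodesic flow is Anosov. There are $q>2$ and $\vartheta_0<(n-1)/2$ such that, for large $\lambda$, some function $\psi$ on $M$ satisfies
\[
\|\psi\|_2\ll1,\qquad|\langle\psi,\varphi\rangle|\gg1,\qquad\|\psi\|_q\ll\lambda^{\vartheta_0(1/2-1/q)} .
\]
On a hyperbolic surface one can take $q=4$ and any $\vartheta_0>1/10$.
\end{prop}

\medskip\noindent\textbf{Deduction of Theorem~\ref{thm:main} from Proposition~\ref{prop:test}.}
Let $\vartheta>\vartheta_0$ and $\vol(\Omega)\le\lambda^{-\vartheta}$. By H\"older's inequality,
\[
1\ll|\langle\psi,\varphi\rangle|\le\|\psi\|_2\|\varphi\|_{L^2(M\setminus\Omega)}+\vol(\Omega)^{1/2-1/q}\|\psi\|_q .
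\]
The last term is $o(1)$, which proves \eqref{eq:main}. The set $\Omega=\{|\varphi|>\lambda^{\vartheta/2}\}$ has volume at most $\lambda^{-\vartheta}$, so \eqref{eq:main} gives $c\le\lambda^{\vartheta(2-p)/2}\|\varphi\|_p^p$. The remaining eigenfunctions lie in a finite-dimensional space and only affect the constant. \qed

\medskip
We prove the first part of Proposition~\ref{prop:test} in Section~\ref{sec:anosov}. The second part occupies Sections~\ref{sec:three}--\ref{sec:end}.

\subsection{Anosov manifolds}\label{sec:anosov}
Take $\epsilon_0,\Lambda$ from Proposition~\ref{prop:disp}. Cover $M$ by balls $B(x_i,\epsilon_0/8)$, $1\le i\le D$, where $D\ge2$. Put $\rho=h^{1/20}$. Take $\delta_1$ as in Section~\ref{sec:words}, and so small that trajectories starting $O(\rho)$ apart remain $o(1)$ apart up to time $\delta_1\log\lambda$. Set
\[
\kappa=\min(1/20,\Lambda\delta_1/4).
\]

For $\zeta\in S^*M$ let $\mathcal T(\zeta,r)\subset S^*M$ be the $r$-neighborhood of $\{\Phi^s\zeta:|s|\le1\}$. Choose $\beta_\zeta\in\mathcal S$, with uniform bounds, such that
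\[
\mathbf1_{\mathcal T(\zeta,\rho)}\le\beta_\zeta\le\mathbf1_{\mathcal T(\zeta,2\rho)}\quad\text{on }S^*M .
\]
Call $\zeta$ \emph{heavy} if $\mu(\beta_\zeta)\ge h^\kappa$. Take a maximal family of heavy points $\zeta_i$ with disjoint tubes $\mathcal T(\zeta_i,2\rho)$. By \eqref{eq:mu} it has $O(h^{-\kappa})$ members.

By maximality there is $C$ such that, for every heavy $\zeta$, the tube $\mathcal T(\zeta,2\rho)$ lies in the $C\rho$-neighborhood of
\[
Y=\bigcup_i\{\Phi^s\zeta_i:|s|\le3\}.
\]
Choose $\sigma\in\mathcal S$ with $0\le\sigma\le1$ that vanishes on this neighborhood and equals $1$ on $S^*M$ outside the $2C\rho$-neighborhood of $Y$. Then
\begin{equation}\label{eq:light}
\mu(\beta_\zeta\sigma^2)\ll h^\kappa\qquad\text{for every }\zeta\in S^*M,
\end{equation}
because the symbol vanishes if $\zeta$ is heavy and is at most $\beta_\zeta$ otherwise.

\begin{lemma}\label{lem:mass}
For large $\lambda$ we have $\mu(\sigma)\gg1$.
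\end{lemma}

\begin{proof}
Fix an integer $K>4n/(\Lambda\delta_1)$, and put $\eta=(K2^{K+1})^{-1}$ and $\eta'=\Lambda/(4\log D)$. Suppose that $\mu(\sigma)\to0$ along a sequence of eigenfunctions with $\lambda\to\infty$. We may assume that $|\varphi|^2\,d\!\vol$ converges weakly to a measure $\nu$.

Choose radii $r_i\in(\epsilon_0/8,\epsilon_0/4)$ such that the union $\Sigma$ of the spheres $\partial B(x_i,r_i)$ is $\nu$-null. Take $\epsilon_1<\epsilon_0/4$ so small that some smooth $f\colon M\to[0,1]$ equals $1$ within distance $3\epsilon_1$ of $\Sigma$ and satisfies $\int f\,d\nu\le\eta'\eta^2/2$. Let $\phi_i\colon M\to[0,1]$ be smooth, equal to $1$ on $B(x_i,r_i)$, and supported in $B(x_i,r_i+\epsilon_1)$. Use the partition of unity $P_i=\phi_i\prod_{j<i}(1-\phi_j)$. If $f(x)<1$, then one of the $P_i$ equals $1$ throughout $B(x,\epsilon_1)$.

Let $m=\lfloor\delta_1\log\lambda\rfloor$. Call $\zeta\in S^*M$ \emph{regular} if $\sigma(\zeta)<1$ and $\sum_{j<m}f(\Phi^j\zeta)<\eta'm$. Let $\mathcal G$ be the set of words of length $m$ for which $a_\w$ is nonzero at some regular point.

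The set $\{\sigma<1\}$ can be cut into $O(h^{-\kappa})$ pieces such that trajectories from the same piece remain less than $\epsilon_1$ apart for $m$ steps. If a piece contains a regular point, then all but $\eta'm$ letters of the words arising from that piece are forced. Hence
\[
|\mathcal G|\ll h^{-\kappa}D^{\eta'm}\ll e^{\Lambda m/2}.
\]

Put $B=\sum_{\w\in\mathcal G}A_\w$. Since $a_{\mathcal G}=1$ at regular points, on $S^*M$ we have
\[
(1-a_{\mathcal G})^2\le\sigma+\frac1{\eta'm}\sum_{j<m}f\circ\Phi^j .
\]
As $\varphi$ is an eigenfunction of $U$, Egorov's theorem gives $\mu(f\circ\Phi^j)=\int f\,d\nu+o(1)$. By \eqref{eq:mu} and \eqref{eq:egorov} we obtain $\|B\varphi-\varphi\|_2^2\le\eta^2/2+o(1)$, and also $\|B\Pi\|\le2$. Moreover $\|B(j)\varphi-\varphi\|_2$ does not depend on $j$. Telescoping therefore gives, for large $\lambda$,
\[
\big\|\varphi-B((K-1)m)\Pi\cdots B(m)\Pi\,B\Pi\varphi\big\|_2\le K2^K\eta=\tfrac12 .
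\]
Up to a negligible error, the product applied to $\varphi$ is a sum of $|\mathcal G|^K$ terms $A_\w\varphi$ with words of length $Km$. By Proposition~\ref{prop:disp} its norm is $O(h^{-n}e^{-\Lambda Km/2})=o(1)$. This contradicts $\|\varphi\|_2=1$.
\end{proof}

Fix a real Schwartz function $\chi$ with $\chi(0)=1$ and $\operatorname{supp}\hat\chi\subset[-\frac14,\frac14]$, and put
\[
\psi=\chi(\sqrt\Delta-\lambda)\Op(\sigma)\varphi .
\]
Then $\|\psi\|_2+\lambda^{-1}\|(\Delta-\lambda^2)\psi\|_2\ll1$ and $\operatorname{Re}\langle\psi,\varphi\rangle=\mu(\sigma)\gg1$.

\begin{lemma}\label{lem:KN}
We have $\|\psi\|_{\mathrm{KN}}\ll h^{\kappa/2}$.
\end{lemma}

\begin{proof}
Let $\gamma$ be a unit geodesic segment, and let $\pm\zeta$ be its unit covectors at the midpoint. Take a cutoff on $M$ that equals $1$ within distance $\rho^2/2$ of $\gamma$ and vanishes beyond distance $\rho^2$. As a function on $S^*M$, write it as $b_++b_-+b_0$, with terms in $\mathcal S$ taking values in $[0,1]$. For a small constant $c>0$, we arrange that $b_\pm$ are supported within $c\rho$ of the two lifts of $\gamma$, and that $b_0$ vanishes within $c\rho/2$ of both lifts. Since $\psi-\Pi\psi$ is negligible, it suffices to estimate $\Op(b_\pm)\psi$ and $\Op(b_0)\psi$.

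Write $\chi(\sqrt\Delta-\lambda)=\frac1{2\pi}\int\hat\chi(s)e^{is(\sqrt\Delta-\lambda)}ds$. For $|s|\le\frac14$ we have $(b_\pm\circ\Phi^s)^2\le\beta_{\pm\zeta}$ on $S^*M$, provided that $c$ is small. Egorov's theorem, \eqref{eq:mu} and \eqref{eq:light} give $\|\Op(b_\pm)\psi\|_2\ll h^{\kappa/2}$.

A geodesic of length $s\le\frac12$ with both ends within $\rho^2$ of $\gamma$ starts within $O(\rho^2/s)$ of one of the lifts of $\gamma$. Hence $b_0\cdot(b_0\circ\Phi^s)=0$ for $C'\rho\le|s|\le\frac12$, with a suitable constant $C'$. It follows that
\[
\|\Op(b_0)\chi(\sqrt\Delta-\lambda)\|^2\ll\int_{|s|\le1/2}\|\Op(b_0)e^{is\sqrt\Delta}\Op(b_0)^*\|\,ds\ll\rho\le h^\kappa. \qedhere
\]
\end{proof}

The part of $\psi$ with spectrum above $2\lambda$ is negligible in every Sobolev norm. So Proposition~\ref{prop:KN} gives
\[
\|\psi\|_q\ll\lambda^{\frac{n-1}2(\frac12-\frac1q)-\theta\kappa/2}.
\]
This proves the first part of Proposition~\ref{prop:test}.

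\subsection{The three-block estimate}\label{sec:three}
From now on $M$ is a hyperbolic surface, and we use the notation of Section~\ref{sec:letters}. Let $P'$ and $P''$ be the marginals of $P$ on the first and on the last $2k-1$ letters.

\begin{prop}\label{prop:three}
We have $\|P'-P''\|=o(1)$ and $\Ent(P)-\Ent(P')\ge\ell/2-o(\ell)$.
\end{prop}

We first show that $P$ hardly depends on the choice of lift. For a unit vector $f\in L^2(\R)$ put $P_f(\w)=\int\chi_\w|\J f|^2dp$. Clearly $\|P_f-P_{f'}\|\le2\|f-f'\|_2$.

\begin{lemma}\label{lem:window}
For every fixed unit vector $f$, we have $\|P_f-P\|=o(1)$.
\end{lemma}

\begin{proof}
Consider any sequence of eigenfunctions with $t\to\infty$ and any sets $E_t\subset\A^{2k}$. Put $\Theta=\sum_{\w\in E_t}\chi_\w$. The operators $B_t=\J^*\Theta\J$ on $L^2(\R)$ have norm at most $1$, so we may assume that they converge weakly to an operator $B_\infty$.

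For fixed $\xi$ and $y$, right translation by $u_{\xi e^{-T}}$ or $v_{ye^{-T}}$ moves a trajectory by $O(e^{-b})$ during $[-k\ell,k\ell]$. By Lemma~\ref{lem:letters}(iii), it changes $\Theta$ by $o(1)$ uniformly. Hence \eqref{eq:trans} and \eqref{eq:mod} show that $B_\infty$ commutes with all translations and modulations. It is therefore a scalar. By Lemma~\ref{lem:lift}(ii),
\[
P_f(E_t)-P(E_t)=\langle B_tf,f\rangle-\langle B_tf_t,f_t\rangle\to0 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three}]
For $0\le j,m<N$ put
\[
g_j(x)=e^{2\pi ijx}\mathbf1_{[0,1]}(x),\qquad d_m=N^{-1/2}\sum_je^{-2\pi ijm/N}g_j .
\]
These are two orthonormal bases of the same space. Choose a random point $p\in\X$ with density
\[
\frac1N\sum_j|\J g_j|^2=\frac1N\sum_m|\J d_m|^2 .
\]
Given $p$, choose $j$ and $m$ independently, with probabilities proportional to $|\J g_j(p)|^2$ and $|\J d_m(p)|^2$. These two vectors of values are discrete Fourier transforms of each other, so \eqref{eq:MU} gives
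\begin{equation}\label{eq:UP}
\Ent(j\mid p)+\Ent(m\mid p)\ge\ell .
\end{equation}

Put $p^-=pv_{-je^{-T}}$ and $p^+=pu_{-me^{-T}/N}$. Given $(p,j,m)$, choose the following three blocks independently:
\begin{itemize}
\item a letter $\alpha^-$, with probabilities $\chi_{\alpha}(p^-a_{-k\ell})$;
\item a word $\mathbf c=c_2\cdots c_{2k}$, with probabilities $\prod_{r=2}^{2k}\chi_{c_r}(pa_{(r-k-1)\ell})$;
\item a letter $\alpha^+$, with probabilities $\chi_{\alpha}(p^+a_{k\ell})$.
\end{itemize}

We claim that both $\alpha^-\mathbf c$ and $\mathbf c\alpha^+$ have law $P+o(1)$. During the time interval $[(1-k)\ell,k\ell]$ described by $\mathbf c$, the trajectories of $p^\pm$ stay within $O(e^{-b})$ of the trajectory of $p$. So, at a cost of $o(1)$, we may draw $\mathbf c$ from $p^-$ or from $p^+$ in place of $p$.

By \eqref{eq:mod}, the law of $p^-$ is within $o(1)$ of $|\J g_0|^2dp$ in total variation. Hence $\alpha^-\mathbf c$ has law $P_{g_0}+o(1)=P+o(1)$, by Lemma~\ref{lem:window}.

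Next, $d_m(x)=\tilde d_m^{(\ell)}(x-m/N)$, where
\[
\tilde d_m(x)=\mathbf1_{[-m,N-m]}(x)\,\frac1N\sum_je^{2\pi ijx/N}.
\]
By \eqref{eq:trans}, the law of $p^+a_\ell$ given $m$ is $|\J\tilde d_m|^2dp$. The index $m$ is uniformly distributed, so with probability $1-o(1)$ it lies in $[\sqrt N,N-\sqrt N]$. For such $m$, the unit vectors $\tilde d_m$ converge pointwise to the unit vector $\int_0^1e^{2\pi ixy}dy$, and hence converge in $L^2$. Lemma~\ref{lem:window} now shows that $\mathbf c\alpha^+$ has law $P+o(1)$. This proves the claim.

In particular $P'$ and $P''$ are both within $o(1)$ of the law of $\mathbf c$, which is the first assertion. Since $\log|\A^{2k}|\ll\ell$, we also get
\begin{equation}\label{eq:cond}
\Ent(\alpha^\pm\mid\mathbf c)=\Ent(P)-\Ent(P')+o(\ell).
\end{equation}

Finally, the outer letters nearly determine $j$ and $m$. Fix $p$ and $\alpha^+$, and let $m,m'$ be two compatible indices. At time $s$, the corresponding trajectories differ by $u_\xi$ with $|\xi|=|m-m'|e^{s-T-\ell}$. At $s=k\ell$ this is at most $e^{-b}$, and the trajectories stay within $4r_0$ of each other until $s=(k+1)\ell$. Since $r_0$ is small, this forces $|m-m'|\ll e^b$. Running time backwards from $(1-k)\ell$ to $-k\ell$ shows in the same way that $p$ and $\alpha^-$ leave $O(e^b)$ possibilities for $j$.

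Given $p$, the word $\mathbf c$ is independent of $\alpha^\pm$. Therefore
\[
\Ent(m\mid p)\le\Ent(\alpha^+\mid p)+b+O(1)\le\Ent(\alpha^+\mid\mathbf c)+o(\ell),
\]
and likewise $\Ent(j\mid p)\le\Ent(\alpha^-\mid\mathbf c)+o(\ell)$. Combining these bounds with \eqref{eq:UP} and \eqref{eq:cond} finishes the proof.
\end{proof}

\subsection{Concatenating blocks}
For $1\le r\le k$, let $P_r$ be the marginal of $P$ on the central $2r$ letters. Put
\[
\delta=\frac{k+2}5,\qquad\mathcal H_r=\{\mathbf v\in\A^{2r}:P_r(\mathbf v)\ge N^{\delta-r}\}.
\]
Then $|\mathcal H_r|\le N^{r-\delta}$, and in particular $\mathcal H_r$ is empty for $r<\delta$. Call $\w\in\A^{2k}$ \emph{light} if, for every $r$, its central subword of length $2r$ lies outside $\mathcal H_r$.

\begin{prop}\label{prop:light}
For large $t$, the light words have total $P$-probability at least $(64k^2)^{-2}$.
\end{prop}

The proof uses a counting lemma. Put $L=64k^2$, and call a word in $\A^L$ \emph{covered} if none of its subwords of $2k$ consecutive letters is light.

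\begin{lemma}\label{lem:cover}
The number of covered words is $O_k(N^{L/2-5k})$.
\end{lemma}

\begin{proof}
Let $w_1\cdots w_L$ be covered. For each integer $c\in[k,L-k]$ choose $r(c)\in[\delta,k]$ with
\[
w_{c-r(c)+1}\cdots w_{c+r(c)}\in\mathcal H_{r(c)} .
\]
There are $O_k(1)$ possible functions $r(\cdot)$, so we may fix one.

Specify the first $k$ letters freely. Suppose that the first $x$ letters have been specified, where $k\le x\le L-2k$. We have $c-r(c)<x$ at $c=x$, and $c-r(c)\ge x$ at $c=x+k$. Let $c\in(x,x+k]$ be the least integer with $c-r(c)\ge x$. Define the gap and the overlap by
\[
g=c-r(c)-x\ge0,\qquad o=x-(c-1)+r(c-1)>0 .
\]
Then
\[
g+o=r(c-1)-r(c)+1\le k-\delta+1=4\delta-1 .
\]
So one of $g$ and $o$ is at most $2\delta-\frac12$.

If $g\le2\delta-\frac12$, specify the $g$ letters of the gap and then the block centered at $c$. We reach $x'=x+g+2r(c)$, and the number of choices is
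\[
O_k(N^{g+r(c)-\delta})=O_k\big(N^{(x'-x)/2+g/2-\delta}\big).
\]
Otherwise, specify the block centered at $c-1$. We reach $x'=x+2r(c-1)-o$, and the number of choices is at most
\[
N^{r(c-1)-\delta}=N^{(x'-x)/2+o/2-\delta}.
\]
In both cases $0<x'-x\le2k$, and the exponent is at most
\[
\frac{x'-x}2-\frac14\le(x'-x)\Big(\frac12-\frac1{8k}\Big).
\]
Repeat this until fewer than $2k$ letters remain, and specify those freely. The total exponent is at most $L/2-L/(8k)+3k=L/2-5k$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:light}]
We build a random word $\mathbf z$ of length $L$. Its first $2k$ letters have law $P$. Each later letter is drawn from the conditional law, under $P$, of the last letter given the preceding $2k-1$. On conditions of probability zero we use any law.

Since $\|P'-P''\|=o(1)$, induction shows that each subword of $2k$ consecutive letters has law $P+o(1)$. By Proposition~\ref{prop:three}, each new letter then adds entropy at least $\ell/2-o(\ell)$. Thus
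\[
\Ent(\mathbf z)\ge(L/2-k)\ell-o(\ell).
\]
Let $\eta$ be the $P$-probability of the light words. The word $\mathbf z$ fails to be covered with probability at most $L\eta+o(1)$. Lemmas~\ref{lem:cover} and~\ref{lem:letters}(i) give
\[
\Ent(\mathbf z)\le(L/2-5k)\ell+L^2\eta\,\ell+o(\ell).
\]
Hence $L^2\eta\ge4k-o(1)$.
\end{proof}

\subsection{An $L^4$ estimate}
For $p\in\X$ and $0<\rho\le1$, let
\[
Q(p,\rho)=\{pu_xv_ya_s:|x|\le\rho,\ |y|\le\rho,\ |s|\le1\}.
\]

\begin{prop}\label{prop:L4}
Let $\mathcal M\ge1$, and let $W\in L^2(\X)$ satisfy $\|W\|_2\le1$ and
\[
\int_{Q(p,\rho)}|W|^2\le\mathcal M\rho\qquad\text{for all }p\in\X\text{ and }t^{-1/2}\le\rho\le1 .
\]
Then $\|\mathcal B^*W\|_4\ll_\epsilon t^\epsilon\mathcal M^{1/4}$ for every $\epsilon>0$.
\end{prop}

\begin{proof}
Splitting $W$ into finitely many pieces and conjugating $\Gamma$, we may assume that $W$ is supported in a small neighborhood $O$ of the identity in $G$. Then $\mathcal B^*W$ is the $\Gamma$-periodization of
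\[
\tilde\psi(z)=c_t\int_OW(p)\int\omega(s)e^{its}K(z,pa_s)\,ds\,dp .
\]
This function is supported in a fixed compact set $Z\subset\mathbb H^2$, so it suffices to bound $\|\tilde\psi\|_{L^4(Z)}$. Fix a smooth compactly supported function $\chi_Z\ge\mathbf1_Z$, and take $O$ small in terms of its support. By \eqref{eq:kernel},
\begin{equation}\label{eq:super}
\begin{gathered}
\tilde\psi=\frac{c_t}{2\pi}\int_0^\infty\varkappa_t(\tau)V_\tau\,\tau\tanh(\pi\tau)\,d\tau,\\
V_\tau(z)=\int_OW(p)\langle E_z^\tau,R_\tau(p)F_\tau\rangle\,dp .
\end{gathered}
\end{equation}

Let $\epsilon>0$ be small and put $\varrho=t^{-1/2+2\epsilon}$. The range $|\tau-t|>t^\epsilon$ contributes negligibly, so fix $\tau$ with $|\tau-t|\le t^\epsilon$. By Lemma~\ref{lem:lift}(i), we may replace $F_\tau$ by a smooth truncation $F$ to $|x|\le2t^{-1/2+\epsilon}$, at a negligible cost. The formula for $F_\tau$ gives $\partial_x^jF=O(t^{(1/2+\epsilon)j})$. Put
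\[
\phi_p(z)=\langle E^\tau_z,R_\tau(p)F\rangle .
\]

\emph{Localization.} On compact sets we have $|\phi_p|\ll\varrho$. When $p$ is the identity and $|\operatorname{Re}z|\ge\varrho$, the phase $\tau\log|x-z|^2$ has $x$-derivative of size $\gg t^{1/2+2\epsilon}$ on the support of $F$. Integration by parts shows that $\phi_p(z)$ is then negligible. By equivariance, for every $p\in O$ the function $\phi_p$ is negligible on $\operatorname{supp}\chi_Z$ outside a tube $T_p\subset\operatorname{supp}\chi_Z$ of width $O(\varrho)$ around the geodesic $s\mapsto pa_s$. Also, $R_\tau(p)F$ is bounded and is supported within $O(\varrho)$ of the forward endpoint $x(p)$ of that geodesic. This endpoint is close to $0$.

\emph{Cancellation.} Consider
\[
I(p_1,\dots,p_4)=\int\chi_Z\,\phi_{p_1}\phi_{p_2}\overline{\phi_{p_3}\phi_{p_4}}\,d\!\vol .
\]
Write each $\phi_{p_i}$ as an integral over a variable $x_i$. The phase in $z$ is then $-2\tau\log|S_1(z)/S_2(z)|$, where
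\[
S_1=(z-x_1)(z-x_2),\qquad S_2=(z-x_3)(z-x_4).
\]
We have $S_1-S_2=\alpha z+\beta$ with $\alpha,\beta$ real. Put $\varsigma=|\alpha|+|\beta|$. On $\operatorname{supp}\chi_Z$, all derivatives of $\log|S_1/S_2|$ are $O(\varsigma)$, and
\[
S_2^2\,(S_1/S_2)'=-z(\alpha z+2\beta)+O\big(\varsigma\max_i|x_i|\big).
\]
Since $\operatorname{Im}z\gg1$ and $O$ is small, the gradient of $\log|S_1/S_2|$ has size $\asymp\varsigma$. So the $z$-integral is negligible unless $\varsigma\le\varrho^2$.

If $\varsigma\le\varrho^2$, then $(x_1-x_3)(x_1-x_4)=O(\varrho^2)$ and $x_1+x_2-x_3-x_4=O(\varrho^2)$. Hence $I$ is negligible unless, possibly after exchanging $p_3$ and $p_4$,
\begin{equation}\label{eq:pair}
x(p_1)-x(p_3)=O(\varrho),\qquad x(p_2)-x(p_4)=O(\varrho).
\end{equation}
In all cases, $|I|\ll\varrho^4\vol(\bigcap_iT_{p_i})$ up to a negligible error.

\emph{Summation.} For $p,p'\in O$, write $p'=pu_xv_ya_s$ with small $x,y,s$, and put $D(p,p')=|x|+|y|$. This is comparable to the distance between the two oriented geodesics. If their tubes meet and $D(p,p')$ exceeds a large multiple of $\varrho$, then their directions there differ by an angle $\gg D(p,p')$. Thus
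\[
\vol(T_p\cap T_{p'})\ll\frac{\varrho^2}{\varrho+D(p,p')} .
\]
If \eqref{eq:pair} holds and the four tubes meet, then $D(p_1,p_3)\ll\varrho$ and $D(p_2,p_4)\ll\varrho$. Given $(p_1,p_2)$, this confines $(p_3,p_4)$ to a set of measure $O(\varrho^4)$, and conversely. We now use
\[
\prod_i|W(p_i)|\le|W(p_1)W(p_2)|^2+|W(p_3)W(p_4)|^2 .
\]
Up to a negligible error, this gives
\[
\|V_\tau\|_{L^4(Z)}^4\ll\varrho^{10}\iint\frac{|W(p)|^2|W(p')|^2}{\varrho+D(p,p')}\,dp\,dp'\ll\varrho^{10}\mathcal M\log t .
\]
The last step follows from the hypothesis on $W$ by a dyadic decomposition in $D(p,p')$. Minkowski's inequality in \eqref{eq:super} and $c_t\asymp t^{1/4}$ now yield
\[
\|\tilde\psi\|_4\ll t^{5/4}\varrho^{5/2}(\mathcal M\log t)^{1/4}=t^{5\epsilon}(\mathcal M\log t)^{1/4}. \qedhere
\]
\end{proof}

\subsection{Construction of the test function}\label{sec:end}
Put
\[
\Theta=\sum_{\w\text{ light}}\chi_\w,\qquad W=\Theta\Psi,\qquad\psi=\mathcal B^*W .
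\]
Then $\|W\|_2\le1$, and $\|\psi\|_2\ll1$ by Lemma~\ref{lem:lift}(iii). By Proposition~\ref{prop:light},
\[
\langle\psi,\varphi\rangle=\langle W,\Psi\rangle=\int\Theta|\Psi|^2\,dp\gg_k1 .
\]

It remains to check the hypothesis of Proposition~\ref{prop:L4}. Let $1\le r\le k$ and $\rho\le N^{-r}$. The trajectories starting in $Q(p,\rho)$ stay a bounded distance apart, on the universal cover, during $[-r\ell,r\ell]$. For each of the $2r$ central blocks, the image of $Q(p,\rho)$ at the starting time of that block is therefore covered by $O(1)$ balls of $d_\ell$-radius $r_0$. By Lemma~\ref{lem:letters}(ii), only $O_k(1)$ central words of length $2r$ occur on $Q(p,\rho)$. Those that extend to a light word have $P_r$-probability less than $N^{\delta-r}$. Since $|W|^2\le\Theta|\Psi|^2$, we get
\[
\int_{Q(p,\rho)}|W|^2\ll_kN^{\delta-r}.
\]
This also holds trivially for $r=0$.

For large $t$ we have $N^{-k-1}\le t^{-1/2}$. So each $\rho\in[t^{-1/2},1]$ lies between $N^{-r-1}$ and $N^{-r}$ for some $0\le r\le k$. The hypothesis of Proposition~\ref{prop:L4} therefore holds with
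\[
\mathcal M\ll_kN^{\delta+1}\le t^{\frac1{10}+\frac7{10k}} .
\]
Given $\vartheta_0>1/10$, we take $k$ large and $\epsilon$ small and obtain $\|\psi\|_4\ll\lambda^{\vartheta_0/4}$. This completes the proof of Proposition~\ref{prop:test}. \qed

\begin{thebibliography}{CLT26}

\bibitem[Ana08]{Ana08} N.~Anantharaman, \emph{Entropy and the localization of eigenfunctions}, Ann. of Math. (2) \textbf{168} (2008).

\bibitem[AN07]{AN07} N.~Anantharaman and S.~Nonnenmacher, \emph{Half-delocalization of eigenfunctions for the Laplacian on an Anosov manifold}, Ann. Inst. Fourier \textbf{57} (2007).

\bibitem[Ber77]{Ber77} M.~V. Berry, \emph{Regular and irregular semiclassical wavefunctions}, J. Phys. A \textbf{10} (1977).

\bibitem[BS17]{BS17} M.~D. Blair and C.~D. Sogge, \emph{Refined and microlocal Kakeya--Nikodym bounds of eigenfunctions in higher dimensions}, Comm. Math. Phys. \textbf{356} (2017).

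\bibitem[BS18]{BS18} M.~D. Blair and C.~D. Sogge, \emph{Concerning Toponogov's theorem and logarithmic improvement of estimates of eigenfunctions}, J. Differential Geom. \textbf{109} (2018).

\bibitem[BR02]{BR02} A.~Bouzouina and D.~Robert, \emph{Uniform semiclassical estimates for the propagation of quantum observables}, Duke Math. J. \textbf{111} (2002).

\bibitem[CD26]{CD26} A.~Cohen and S.~Dyatlov, \emph{Nonlinear uncertainty principle}, arXiv:2610.37549.

\bibitem[CLT26]{CLT26} A.~Cohen, Z.~Li, and Z.~Tao, \emph{Escape of mass for finite-area hyperbolic surfaces}, arXiv:2610.37573.

\bibitem[Cor77]{Cor77} A.~C\'ordoba, \emph{The Kakeya maximal function and the spherical summation multipliers}, Amer. J. Math. \textbf{99} (1977).

\bibitem[DJ18]{DJ18} S.~Dyatlov and L.~Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. \textbf{220} (2018).

\bibitem[Fef73]{Fef73} C.~Fefferman, \emph{A note on spherical summation multipliers}, Israel J. Math. \textbf{15} (1973).

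\bibitem[Hel84]{Hel84} S.~Helgason, \emph{Groups and geometric analysis}, Academic Press, 1984.

\bibitem[HS25]{HS25} X.~Huang and C.~D. Sogge, \emph{Curvature and sharp growth rates of log-quasimodes on compact manifolds}, Invent. Math. \textbf{239} (2025).

\bibitem[LL03]{LL03} F.~Ledrappier and E.~Lindenstrauss, \emph{On the projections of measures invariant under the geodesic flow}, Int. Math. Res. Not. (2003).

\bibitem[Lin01]{Lin01} E.~Lindenstrauss, \emph{On quantum unique ergodicity for $\Gamma\backslash\mathbb H\times\mathbb H$}, Int. Math. Res. Not. (2001).

\bibitem[MU88]{MU88} H.~Maassen and J.~B.~M. Uffink, \emph{Generalized entropic uncertainty relations}, Phys. Rev. Lett. \textbf{60} (1988).

\bibitem[Mar16]{Mar16} S.~Marshall, \emph{Geodesic restrictions of arithmetic eigenfunctions}, Duke Math. J. \textbf{165} (2016).

\bibitem[OW83]{OW83} D.~Ornstein and B.~Weiss, \emph{The Shannon--McMillan--Breiman theorem for a class of amenable groups}, Israel J. Math. \textbf{44} (1983).

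\bibitem[Sar95]{Sar95} P.~Sarnak, \emph{Arithmetic quantum chaos}, The Schur lectures (1992), Israel Math. Conf. Proc. \textbf{8}, 1995.

\bibitem[Soa26]{Soa26} L.~Soares, \emph{Resonance counting and spectral gaps for hyperbolic surfaces via Fourier decay}, arXiv:2610.17276.

\bibitem[Sog88]{Sog88} C.~D. Sogge, \emph{Concerning the $L^p$ norm of spectral clusters for second-order elliptic operators on compact manifolds}, J. Funct. Anal. \textbf{77} (1988).

\bibitem[SZ11]{SZ11} C.~D. Sogge and S.~Zelditch, \emph{Lower bounds on the Hausdorff measure of nodal sets}, Math. Res. Lett. \textbf{18} (2011).

\bibitem[Zwo12]{Zwo12} M.~Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics \textbf{138}, Amer. Math. Soc., 2012.

\end{thebibliography}

\end{document}
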